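\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\m}{\mathfrak M}
\newcommand{\U}{\mathfrak U}
\newcommand{\B}{\mathfrak B}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathbb E}
\newcommand{\e}{\mathsf e}
\newcommand{\RG}{\mathbf R\Gamma}
\newcommand{\RH}{\mathbf R\mathrm{Hom}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}

\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\begin{document}
\baselineskip=16pt

\title{Strange duality for arbitrary surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Strange duality is established over every smooth complex projective surface, for derived moduli stacks of Bridgeland semistable complexes and in all cohomological degrees. The two classes may have any positive ranks and need not be primitive. Their discriminants are required to satisfy a lower bound. The isomorphism is obtained from a residue formula which inverts the theta pairing.
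\end{abstract}
\maketitle

\section{Introduction}

\subsection{The theta pairing}

Let $X$ be a smooth complex projective surface with canonical class $K$. Let $v$ and $w$ be numerical $K$-theory classes of ranks $r,s\geq 1$ with
$$\chi(v\cdot w)=0.$$
Fix complexes $E_*$ and $F_*$ in these classes, and let $E$ and $F$ vary in moduli with the same classes and determinants as $E_*$ and $F_*$. The two moduli spaces carry the line bundles
$$\Theta_w=\det\RG(E\otimes F_*)^{-1},\qquad \Theta_v=\det\RG(E_*\otimes F)^{-1}.$$
When $\RG(E\otimes F)$ is concentrated in degrees $0$ and $1$, its determinant is a section $\theta$ of $\Theta_w\boxtimes\Theta_v$. Le Potier's strange duality problem is the following.

\begin{question}
Does $\theta$ put the spaces of sections of $\Theta_w$ and $\Theta_v$ in duality?
\end{question}

The analogue for curves is a theorem \cite{Be}, \cite{MO1}. For surfaces, Marian and Oprea \cite{MOY} reached arbitrarily high ranks on generic $K3$ surfaces, by reducing to Hilbert schemes of points through an elliptic fibration. Further results on $K3$, abelian and elliptic surfaces are in \cite{MO3}, \cite{BM2}, \cite{C}, \cite{BMOY}, \cite{Mk}. For rational surfaces, see among others \cite{D}, \cite{A}, \cite{GY}, \cite{BGJ}. The case $r=s=1$ works on any surface \cite{MO2}. We know of no higher rank result which is valid for all surfaces.

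Two choices have to be made in order to pose the question on a general $X$. The first is the notion of stability. Gieseker stability of $E$ takes no account of $w$. We use Bridgeland stability, as Bayer and Macr\`i \cite{BM2} do for $K3$ surfaces, and we let each class dictate the stability of the other. Put
$$\nu=\frac{c_1}{\rk},\qquad \Delta=\frac{\nu^2}{2}-\frac{\ch_2}{\rk},\qquad B_w=\frac K2-\nu(w),\qquad a_w=\Delta(w)-\chi(\OO_X)+\frac{K^2}{8}.$$
With $\ch^B=e^{-B}\ch$, the Riemann-Roch formula reads
\begin{equation}\label{rr}
\chi(u\cdot w)=s\left(\ch_2^{B_w}(u)-a_w\rk u\right).
\end{equation}
If $\omega$ is ample and $\omega^2=2a_w$, this is a multiple of the real part of the central charge of the standard stability condition $\sigma_{\omega,B_w}$. We let $\m_v$ be the stack of $\sigma_{\omega,B_w}$-semistable objects of phase $1/2$, class $v$ and determinant $\det E_*$. It does not depend on $\omega$. The stack $\m_w$ is defined by exchanging $v$ and $w$.

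The second choice concerns obstructions. On surfaces of general type, Verlinde numbers are defined using virtual structure sheaves \cite{GK}, and G\"ottsche has proposed that these numbers obey a virtual form of strange duality, see \cite{G}. We accordingly give $\m_v$ and $\m_w$ their natural derived structures. Line bundles may then have cohomology in negative as well as positive degrees, and $\theta$ induces maps
$$\mathsf D: H^{-i}(\m_v,\Theta_w)^{\vee}\to H^{i}(\m_w,\Theta_v),\qquad i\in\mathbb Z.$$
Here $\det \RG(E\otimes F)^{-1}$ is identified with $\Theta_w\boxtimes\Theta_v$ as in Section \ref{dets}.

\subsection{Results}

Fix a closed convex cone $\mathcal C\subset \mathrm{NS}(X)_{\mathbb R}$ whose nonzero elements are ample. We prove

\begin{theorem}\label{main}
There is a constant $C$, depending only on $X$ and $\mathcal C$, with the following property. Let $v$ and $w$ be classes of ranks $r,s\geq1$ with $\chi(v\cdot w)=0$, such that
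\begin{itemize}
\item[(i)] $H=\nu(v)+\nu(w)$ lies in $\mathcal C$, and $h=\sqrt{H^2}\geq 1$,
\item[(ii)] $r\Delta(v)\geq Csh$ and $s\Delta(w)\geq Crh$.
\end{itemize}
Then $\m_v$ and $\m_w$ are quasi-smooth, the section $\theta$ is defined on their product, and
$$\mathsf D: H^{-i}(\m_v,\Theta_w)^{\vee}\to H^{i}(\m_w,\Theta_v)$$
is an isomorphism of finite dimensional vector spaces for every $i$.
\end{theorem}

Nothing is assumed about the Kodaira dimension, the geometric genus or the irregularity of $X$. Strictly semistable objects are allowed, and the hypotheses are unchanged when $(v,w)$ is replaced by $(kv,kw)$. Since $h^2$ is close to $2\Delta(v)+2\Delta(w)$, condition (ii) asks, for fixed ranks, that each discriminant exceed a constant times the square root of the other.

\begin{corollary}\label{c1}
Under the assumptions of Theorem \ref{main}, the virtual Verlinde numbers agree,
$$\chi(\m_v,\Theta_w)=\chi(\m_w,\Theta_v).$$
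If both stacks have the expected dimension, then the theta bundles have no higher cohomology, and $\mathsf D$ is an isomorphism between the ordinary spaces of sections.
\end{corollary}

When $K$ is trivial and the classes are primitive, the statement can be made on smooth varieties.

\begin{corollary}\label{c2}
Let $X$ be any $K3$ or abelian surface, and let $v,w$ be primitive classes as in Theorem \ref{main}. Let $M_v$ and $M_w$ be the smooth projective moduli spaces with fixed determinant for general small perturbations of the two stability conditions. Then $\mathsf D:H^0(M_v,\Theta_w)^\vee\to H^0(M_w,\Theta_v)$ is an isomorphism.
\end{corollary}

We do not compare $\m_v$ with the Gieseker moduli space, so the duality for Gieseker semistable sheaves on a general surface is not claimed. Nor do we know whether cohomology in degrees $i\neq 0$ actually occurs.

The proof starts from an object $V$ of class $v^\vee+w$, and considers exact triangles
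$$E^\vee\to V\to F.$$
Such triangles are the basis of the arguments for curves \cite{Be}, \cite{MO1} and quivers \cite{DSW}, and of the program of Bertram, Goller and Johnson for surfaces \cite{BGJ}. In those works the triangles are finite in number, and they are counted. We integrate over them instead, by Grothendieck duality. If the map $V\to F$ is scaled to zero, then $\theta(E,F')$ acquires a pole, and it does so exactly where $F=F'$. The residue theorem therefore expresses a given section of $\Theta_v$, evaluated at $F'$, as an integral of the sections $\theta(E,F')$. The model is the residue proof of Lagrange interpolation, or of the duality given by the B\'ezoutian. No dimension count or transversality is required.

Three difficulties remain. The objects $E$ in the integral can be unstable, so theta functions must be extended to them. For this we use the quantization theorem of Teleman \cite{Te}, in the derived form due to Halpern-Leistner \cite{HL2}. Next, the stack $\m_w$ is not proper, and we replace it by a space of framed objects. Finally, the determinant of $F$ must be allowed to move. When $p_g>0$, it moves also in the derived directions of the Picard scheme.

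Section 2 collects the facts we need on stability and determinants. Section 3 constructs $V$ and extends the theta functions, and Section 4 constructs the framing. The residue formula is proved in Section 5, and the theorem is deduced in Section 6.

\section{The moduli stacks and their theta bundles}

\subsection{Stability conditions}

We refer to \cite{Br}, \cite{AB} and \cite[Section 6]{MS}. Let $\omega$ be a real ample class, $\rho=\sqrt{\omega^2}$ and $\hat\omega=\omega/\rho$. The stability condition $\sigma_{\omega,B}$ has central charge
$$Z=-\frac1\rho\left(\ch_2^B-\frac{\rho^2}2\rk\right)+i\,\hat\omega\cdot\ch_1^B,$$
and we write $\mathcal P_{\omega,B}$ for its slicing. The heart $\mathcal P_{\omega,B}((0,1])$ consists of complexes in degrees $-1$ and $0$, with $\mathcal H^{-1}$ torsion free of slopes $\leq \omega\cdot B$ and $\mathcal H^0$ of slopes $>\omega\cdot B$. These stability conditions depend continuously on $(\omega,B)$. Skyscraper sheaves have phase $1$, and a line bundle $L$ is semistable if $c_1(L)-B$ is proportional to $\omega$. Set
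$$(u,u')=c_1(u)c_1(u')-\rk u\,\ch_2(u')-\rk u'\,\ch_2(u).$$
The class $u$ of a semistable object satisfies the Bogomolov inequalities
\begin{equation}\label{bog}
(\hat\omega\cdot\ch_1^B u)^2\geq 2\rk u\,\ch_2^Bu,\qquad (u,u)\geq -c\,(\hat\omega\cdot\ch_1^Bu)^2,
\end{equation}
where $c$ can be taken uniform for $\omega\in\mathcal C$.

For $a>0$, consider the abelian category
$$\mathcal S(B,a)=\mathcal P_{\omega,B}(1/2),\qquad \omega^2=2a.$$
By Martinez \cite{Ma}, the functor $E\mapsto E^\vee[1]$ takes $\mathcal S(B,a)$ to $\mathcal S(-B,a)$. The next lemma is an instance of the point of view developed by Li \cite{L}.

\begin{lemma}\label{slice}
The category $\mathcal S(B,a)$ is independent of $\omega$. For $\tau\in\mathbb R$ we have
$$\mathcal S\left(B+\tau\hat\omega,\tfrac12(\rho^2+\tau^2)\right)=\mathcal P_{\omega,B}(\phi),\qquad \phi=\tfrac12+\tfrac1\pi\arg(\rho+i\tau).$$
\end{lemma}

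\begin{proof}
Take a path of stability conditions along which a fixed linear form $\ell$ is a real combination of $\mathrm{Re}\,Z$ and $\mathrm{Im}\,Z$, with nonzero coefficient of $\mathrm{Re}\,Z$. The semistable objects with $\ell=0$ and phase in $(0,1)$ do not change along the path. Indeed, the stable factors of such an object also have $\ell=0$. They remain stable nearby and keep a common phase, so semistability is an open condition on the path. It is also closed.

For the first assertion, move $\omega$ with $\omega^2$ fixed. For the second, use the path with $B$-field $B+t\hat\omega$ and ample class of direction $\hat\omega$ and square $\rho^2+\tau^2-(\tau-t)^2$, for $t$ between $0$ and $\tau$.
\end{proof}

\subsection{Derived moduli}\label{derived}

All moduli stacks are open in the derived stack of perfect complexes on $X$, or in a fiber of its determinant map \cite{STV}. Determinants are fixed in the derived Picard {\it scheme}, so that scalar automorphisms are retained. A stack of objects of positive rank is quasi-smooth if $\Ext^i(E,E)=0$ for $i<0$ and $i>2$.

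Suppose that $B$, $\omega^2$ and the ray of $\omega$ are rational. The semistable objects of given class and phase then form an open substack of finite type \cite{To}, \cite{MS}, whose truncation has a proper good moduli space \cite[Section 7]{AHH}. In particular, when this stack is quasi-smooth, line bundles on it have finite dimensional total cohomology. The Harder-Narasimhan polygon is upper semicontinuous in families, and the Harder-Narasimhan strata are $\Theta$-strata in the sense of \cite{HL1}; see also \cite{BLM}. We use two further general facts.

\begin{itemize}
\item[(Q)] Consider a $\Theta$-stratum in a quasi-smooth stack of finite type with affine diagonal. Let $\eta$ be the weight of the determinant of the positive weight part of the cotangent complex along the center of the stratum. If a line bundle has weight $<\eta$ along the center, then removing the stratum does not change its cohomology \cite[Section 2.1]{HL2}.
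\item[(D)] Grothendieck duality holds for proper maps of derived algebraic spaces of finite type, with traces compatible with composition and base change \cite{GR}, \cite[Section 6.4]{Lu}. For a quasi-smooth map $f$, we have $f^!\OO\cong\det\mathbb L_f[\rk \mathbb L_f]$.
\end{itemize}

The last formula is proved in \cite[Volume II, Chapter 9]{GR} for smooth maps and closed embeddings. It follows in general because the invertible complex $f^!\OO$ is constant along the $\mathbb G_m$-equivariant deformation of $f$ to the zero section of its normal bundle \cite{Kh}.

Let $J=\mathrm{Pic}^0(X)$ and $q=\dim J$. Put
$$\Lambda=\mathrm{Sym}\left(H^2(\OO_X)^\vee[1]\right),\qquad \EE=\mathrm{Spec}\,\Lambda.$$
Thus $\Lambda$ is an exterior algebra on generators $\epsilon_i$ of degree $-1$, and $\EE$ is a derived vector space. Choose $(0,2)$-forms $\bar\kappa_i$ representing the dual basis of $H^2(\OO_X)$. The operator $\bar\partial+\sum\epsilon_i\bar\kappa_i$ defines line bundles $\lambda_\epsilon$ for $\epsilon\in\EE$, with $\lambda_{\epsilon+\epsilon'}=\lambda_\epsilon\otimes\lambda_{\epsilon'}$. They identify the neutral component of the derived Picard scheme with the group
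$$\mathbf P=J\times\EE,$$
as one checks on truncations and tangent complexes. Line bundles on $\EE$ and on $\EE\times\EE$ are trivial.

\subsection{Determinants}\label{dets}

If $\mathcal K$ is a perfect complex of rank $0$ and amplitude $[0,1]$, then $\det\mathcal K^{-1}$ has a canonical section $\theta(\mathcal K)$. It is pulled back from the smooth stack of all such complexes, and it is multiplicative in exact triangles. The following lemma replaces the see-saw theorem, which is not available on derived stacks.

\begin{lemma}\label{split}
Let $T$ be a quasi-smooth stack of finite type, and let $E,E',F,F'$ be perfect complexes on $X\times T$. Assume that $E$ and $E'$ have the same numerical class on $X$, and the same determinant up to a line bundle from $T$. Assume the same of $F$ and $F'$. Then
$$\det\RG\left((E-E')\otimes(F-F')\right)$$
is trivial on $T$. For finitely many such data related by pullback, the trivializations can be chosen compatibly.
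\end{lemma}

\begin{proof}
Let $\widetilde T\to T$ be the total space of a perfect complex of amplitude $\leq0$, and let $T'\subset\widetilde T$ be open with complement of large codimension in each fiber. Since $\widetilde T\to T$ is smooth and $\OO_T$ is bounded, local cohomology along the complement vanishes in degrees $\leq1$. So a trivialization over $T'$ extends uniquely to $\widetilde T$, and we can restrict it to the zero section. We may therefore replace $T$ by $T'$.

Suppose $E$ has amplitude $[a,b]$ with $a<b$. For $m$ and $k$ large, the maps $\OO_X(-m)^k[-b]\to E$ which are surjective on $\mathcal H^b$ form such a $T'$, and the cone of the universal map has amplitude $[a,b-1]$. Repeating this, we arrive at a shifted vector bundle, which we may take of rank $d\geq 1$. Next, consider $d-1$ sections of a high twist of this bundle which degenerate only at finitely many points. They again form such a $T'$: a degeneracy curve would meet each of $k$ fixed general very ample curves, and for high twists this imposes at least $k$ conditions. The cokernel is torsion free of rank $1$. The derived stack of such sheaves is the product of a Hilbert scheme and the Picard stack, so the cokernel is $I_\Sigma\otimes L$, with $\Sigma$ pulled back from the Hilbert scheme.

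Perform the same operations, with the same integers, on $E'$. We obtain
$$\pm(E-E')=L\otimes(1-M)-\OO_\Sigma\otimes L+\OO_{\Sigma'}\otimes L\otimes M,$$
where $M$ is a line bundle on the base and $\Sigma,\Sigma'$ have equal length. Write $F-F'$ in the same way and expand the product. The terms containing a factor such as $1-M$ combine into products of two classes of rank $0$ on the base, whose determinants are trivial. Each remaining term is pulled back from the smooth stack which parametrizes two finite subschemes and a line bundle on the first. There the complex is acyclic away from codimension $2$, so its determinant is trivialized.

The construction commutes with pullback if the same auxiliary integers are used on all the bases.
\end{proof}

We apply the lemma with a twist by $\lambda_\epsilon$. On $\m_v\times\EE$ and $\m_w\times\EE$, put
$$\Theta_w=\det\RG(E\otimes F_*\otimes\lambda_\epsilon)^{-1},\qquad\Theta_v=\det\RG(E_*\otimes F\otimes\lambda_\epsilon)^{-1}.$$
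Then
\begin{equation}\label{product}
\det\RG(E\otimes F\otimes\lambda_\epsilon)^{-1}\cong\Theta_w\boxtimes_\EE\Theta_v.
\end{equation}
The same holds for the finitely many other families of objects $E$ which appear below. We take the auxiliary integers large enough for all of them, so that these isomorphisms are compatible. Setting $\epsilon=0$ gives the identification used in the introduction. If $H^0(\m_v\times\m_w,\OO)=\mathbb C$, it is of course the only one up to a scalar.

Define the $\Lambda$-modules
$$\mathsf W_v=\RG(\m_v\times\EE,\Theta_w),\qquad \mathsf W_w=\RG(\m_w\times\EE,\Theta_v).$$
We will see that the stacks are quasi-smooth. The two modules are then bounded, and their derived fibers at $\epsilon=0$ are finite dimensional, so they are perfect. By the K\"unneth formula, $\theta$ gives a $\Lambda$-linear map
$$\mathsf D_\Lambda:\mathsf W_v^\vee\to\mathsf W_w,$$
whose fiber at $\epsilon=0$ is $\mathsf D$.

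\section{Theta functions on unstable objects}

From now on, $v$ and $w$ are as in Theorem \ref{main}, and $n=r+s$. The constants implied by $O(\cdot)$, $\lesssim$ and $\asymp$ depend only on $X$ and $\mathcal C$. The constant $C$ is chosen large compared to all of them. We work with $S=E^\vee$, so that $\RG(E\otimes F)=\RH(S,F)$, and we write $\chi(u,u')=\chi(u^\vee\cdot u')$.

\subsection{A common stability condition}\label{setting}

Orthogonality of $v$ and $w$ means that
$$h^2=2\Delta(v)+2\Delta(w)+H\cdot K-2\chi(\OO_X).$$
Hence $\Delta(v)+\Delta(w)\lesssim h^2$. Since $\Delta(v)\Delta(w)\geq C^2h^2$, both discriminants are $\gtrsim C^2$. Put $\rho_v^2=2a_v$ and $\rho_w^2=2a_w$.

Let $\e(B,a)$ be the real class with Chern character $(1,B,B^2/2-a)$, and set
$$\e_v=\e(B_v,a_v),\qquad \e_w=\e(B_v+H,a_w).$$
By \eqref{rr},
\begin{equation}\label{dualvec}
\chi(v^\vee,u)=-r(\e_v,u),\qquad \chi(w,u)=-s(\e_w,u).
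\end{equation}
We have $(\e_v,\e_v)=\rho_v^2$, $(\e_w,\e_w)=\rho_w^2$, and $(\e_v,\e_w)=a_v+a_w-h^2/2=O(h)$. On the affine line through $\e_v$ and $\e_w$, the quadratic form attains its minimum
$$\rho^2=\frac{\rho_v^2\rho_w^2-(\e_v,\e_w)^2}{h^2}\asymp\frac{\rho_v^2\rho_w^2}{h^2}\gtrsim C^2$$
at a point $\e(B,\rho^2/2)$. This defines $B$ and $\rho$. We put $\hat\omega=H/h$, $\omega=\rho\hat\omega$ and
$$\sigma=\sigma_{\omega,B}.$$
Central charges and phases refer to $\sigma$ unless stated otherwise. The line through $\e_v$ and $\e_w$ consists of the classes
$$\e_\tau=\e\left(B+\tau\hat\omega,\tfrac12(\rho^2+\tau^2)\right),\qquad Z(\e_\tau)=\rho+i\tau,\qquad(\e_\tau,\e_{\tau'})=\rho^2+\tau\tau'.$$

Fix a Euclidean norm on $\mathrm{NS}(X)_{\mathbb R}$, and define
$$\|u\|^2=\rho^2(\rk u)^2+\|\ch_1^Bu\|^2+\rho^{-2}(\ch_2^Bu)^2.$$
We have the identity
$$|Z(u)|^2-(u,u)=\left(\frac{\ch_2^Bu}{\rho}+\frac{\rho\rk u}{2}\right)^2+(\hat\omega\cdot\ch_1^Bu)^2-(\ch_1^Bu)^2.$$
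By the Hodge index theorem, it gives $2|Z(u)|^2-(u,u)\asymp\|u\|^2$. Together with Riemann-Roch and \eqref{bog}, this yields
\begin{align}
&\chi(u,u')=-(u,u')+O(\|u\|\|u'\|/\rho),\label{euler}\\
&\chi(u,u)\geq0\quad\text{if } Z(u)=0,\label{kernel}\\
&\|u\|\lesssim|Z(u)|\quad\text{if $u$ is the class of a semistable object.}\label{support}
\end{align}
Moving $B$ by $O(1)$ changes $Z(u)$ by $O(\|u\|/\rho)$, and \eqref{support} holds uniformly along the way. By the deformation theorem \cite{Br}, the largest and smallest phases of any object change by $O(1/\rho)$. In particular,
\begin{equation}\label{twist}
\text{tensoring with $K$ changes the extreme phases by $O(1/\rho)$.}
\end{equation}

Write $m_v^2=-\chi(v^\vee,v^\vee)$ and $m_w^2=-\chi(w,w)$. By \eqref{dualvec} and \eqref{euler}, the classes $v^\vee$ and $w$ agree with $r\e_v$ and $s\e_w$ up to a relative error $O(1/\rho)$. Hence
$$\|v^\vee\|\asymp|Z(v^\vee)|\asymp m_v\asymp r\rho_v,\qquad \|w\|\asymp|Z(w)|\asymp m_w\asymp s\rho_w,$$
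and the angle from $Z(v^\vee)$ to $Z(w)$ is $\pi/2+O(1/\rho)$. Assumption (ii) becomes
\begin{equation}\label{gap}
\frac{m_v}{m_w}\gtrsim\frac C\rho,\qquad\frac{m_w}{m_v}\gtrsim\frac C\rho.
\end{equation}

Decompose any class as
$$u=\alpha v^\vee+\beta w+u_\perp,\qquad Z(u_\perp)=0.$$
By \eqref{dualvec}, we have $\chi(v^\vee,u_\perp)=\chi(w,u_\perp)=0$. Lemma \ref{slice} shows that the category
$$\mathcal S=\mathcal S(B_v,a_v),$$
which contains the objects of $\m_w$, is a slice $\mathcal P(\phi_\infty)$ of $\sigma$. We use the heart
$$\mathcal A=\mathcal P((\phi_\infty-1,\phi_\infty]).$$
On $\mathcal A$ we have $\alpha\geq0$, with equality exactly on the Serre subcategory $\mathcal S$. Stability is measured by the slope $\beta/\alpha$. Let $\phi_k$ be the phase corresponding to slope $k$. By \eqref{gap}, the differences between the phases
$$\phi_\infty-1<\phi_0<\phi_1<\phi_2<\phi_\infty$$
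are all $\gtrsim C/\rho$.

Let $F\in\mathcal S$, and let $S$ be any object with phases in $(\phi_\infty-1,\phi_2]$. Serre duality and \eqref{twist} show that
\begin{equation}\label{amp}
\RH(S,F)\text{ has amplitude }[0,1].
\end{equation}
They also show that $\RH(S,S)$, and $\RH(F,F')$ for $F'\in\mathcal S$, have amplitude $[0,2]$.

Finally, $E$ belongs to $\mathcal S(B_w,a_w)$ if and only if $S[1]$ belongs to $\mathcal S(B_v+H-K,a_w)$. So $E\mapsto S$ identifies $\m_v$ with a stack of semistable objects for
$$\sigma'=\sigma_{\omega,B-K}.$$
These objects have $\sigma$-phases $\phi_0+O(1/\rho)$. It follows that $\m_v$ and $\m_w$ are quasi-smooth, and that $\theta$ is defined.

\subsection{An object of the total class}

We do not need $V$ to be stable. A direct sum of simple objects with nearly equal phases will do.

\begin{lemma}\label{total}
There is an object
$$V_0=L^{\oplus n}\oplus R$$
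of class $v^\vee+w$ and determinant $\det E_*^{-1}\otimes\det F_*$, whose phases are $\phi_1+O(1/\rho)$. Here $L$ is a line bundle, and either $R$ or $R[1]$ is a nonzero direct sum of line bundles $R_i$ on smooth very ample curves $C_i$.
\end{lemma}

\begin{proof}
Write $r\e_v+s\e_w=n\e_\tau$, and let $\psi=\arg(\rho+i\tau)$, so that $\psi/\pi=\phi_1+O(1/\rho)$. Set $t=\rho\tan(\psi/2)$. The real class $l=\exp(B+t\hat\omega)$ satisfies
$$Z(l)=\frac{(\rho+it)^2}{2\rho}=\frac{\cos\psi}{1+\cos\psi}\,Z(\e_\tau).$$
Suppose that $\tau\geq0$, so that $\tau\geq t$. For a large constant $c$, choose $L$ with
$$c_1(L)=B+(t-c)\hat\omega+O(1).$$
After moving $B$ by $O(1)$, this line bundle is semistable of phase $\psi/\pi$. Its $\sigma$-phases are therefore as required. The class $u=v^\vee+w-n[L]$ has rank $0$, and
$$c_1(u)=n\left((\tau-t+c)\hat\omega+O(1)\right),\qquad Z(u)=nZ(\e_\tau)\left(\frac1{1+\cos\psi}+O(1/\rho)\right).$$
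The error in the first formula does not depend on $c$.

For $c$ large, $c_1(u)$ is a lattice point of large norm in a fixed rational polyhedral cone of ample classes. The lattice points of this cone form a finitely generated monoid. There is a $k_0$ such that any line bundle numerically equivalent to a sum of at least $k_0$ generators is very ample. Grouping the generators in bunches of size between $k_0$ and $2k_0$, we write $c_1(u)=\sum C_i$ with $C_i$ smooth very ample curves of bounded degree. We can adjust one $C_i$ in its numerical class so that the determinant is the required one.

For each $i$, there is a real value of $\chi(R_i)$ for which $Z(R_i)$ would be parallel to $Z(u)$. These values add up to the integer $\chi(u)$. Round each of them up or down, keeping the sum, and choose the $R_i$ accordingly. Rounding changes $Z(R_i)$ by at most $1/\rho$, while $|Z(R_i)|\gtrsim1$. So $Z(R_i)$ has phase $\phi_1+O(1/\rho)$.

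It remains to see that $R_i$ is $\sigma$-semistable. By Lemma \ref{slice}, we must show that $R_i\in\mathcal S(B',a')$, where $\ch_2^{B'}(R_i)=0$ and $2a'\geq\rho^2$. We may use an ample class proportional to $C_i$. A semistable destabilizing subobject is a sheaf $R'$ with $\ch_2^{B'}(R')>a'\rk R'$. If it has rank $0$, then it is a subsheaf of $R_i$, which is impossible. Otherwise \eqref{bog} gives
$$(C_i^2)^2\geq\left(C_i\cdot\ch_1^{B'}R'\right)^2>2a'C_i^2.$$
This contradicts the boundedness of $C_i^2$.

When $\tau<0$, replace $c$ by $-c$, apply the same argument to $-u$, and take $R=\bigoplus R_i[-1]$.
\end{proof}

In particular $V_0\in\mathcal A$, and its Harder-Narasimhan slopes are at most $2$. The same is true after twisting its summands by points of $J$.

\subsection{The extension}

Let $\U$ be the stack of objects $S\in\mathcal A$ of class $v^\vee$ and determinant $\det E_*^{-1}$, all of whose subobjects satisfy
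\begin{equation}\label{region}
\beta\leq\min(1,2\alpha).
\end{equation}
This condition confines the Harder-Narasimhan polygon to a bounded convex region. So $\U$ is open, and by \eqref{support} it is a finite union of strata. Let $\U^{ss}$ be its semistable locus.

Let $\U'$ be the stack of objects of the same class and determinant whose $\sigma'$-phases differ from $\phi_0$ by less than $c/\rho$. We choose the constant $c$ so that $\U'$ contains both $\m_v$ and $\U^{ss}$. By Section \ref{setting}, both $\U$ and $\U'$ are quasi-smooth, and $\theta$ is defined on $(\U\cup\U')\times\EE\times\m_w$.

\begin{proposition}\label{extend}
The cohomology of $\Theta_w$ is unchanged by restriction from $\U\times\EE$ to $\U^{ss}\times\EE$, and from $\U'\times\EE$ to $\m_v\times\EE$.
\end{proposition}

\begin{proof}
Define
$$f(u)=\chi(u,v^\vee+w-u).$$
Consider a Harder-Narasimhan stratum with factors of classes $u_1,\ldots,u_p$. Any integers $k_1>\cdots>k_p$ make it a $\Theta$-stratum. Along its center, $\Theta_w$ has weight $\sum k_i\chi(u_i,w)$, and
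$$\eta=-\sum_{i<j}(k_i-k_j)\chi(u_i,u_j).$$
The weight of $\Theta_w$ minus $\eta$ is therefore
$$\sum_{j<p}(k_j-k_{j+1})\,f(u_1+\cdots+u_j).$$
We are free to make one of the differences $k_j-k_{j+1}$ very large. By (Q), it is enough to find, for each unstable stratum, one step $u$ of the filtration with $f(u)<0$.

Expanding $f$ and using $\chi(v^\vee,w)=0$, we find
\begin{multline*}
f(u)=-\alpha(1-\alpha)m_v^2-\beta(1-\beta)m_w^2+\beta(1-\alpha)\chi(w,v^\vee)\\
+\chi\left(u_\perp,(1-\alpha)v^\vee+(1-\beta)w\right)-\chi(u_\perp,u_\perp).
\end{multline*}
The last term is $\leq0$ by \eqref{kernel}. The two pairings before it vanish when their arguments are exchanged, so \eqref{euler} bounds them. Suppose that
\begin{equation}\label{conds}
0<\alpha<1,\qquad|\beta|\leq\min(1,2\alpha),\qquad\|u_\perp\|\lesssim\alpha(1-\alpha)m_v+|\beta|m_w.
\end{equation}
Then these two terms are
$$\lesssim\frac1\rho\left(\alpha(1-\alpha)(m_v^2+m_vm_w)+|\beta(1-\beta)|m_w^2\right).$$
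Using \eqref{gap}, we conclude that
\begin{equation}\label{festimate}
f(u)\leq-\tfrac12\alpha(1-\alpha)m_v^2-\beta(1-\beta)m_w^2+\tfrac12|\beta(1-\beta)|m_w^2.
\end{equation}

For an unstable object of $\U$, let $u$ be the sum of the factors of positive slope. All factors have $\alpha>0$, so $0<\alpha<1$. By \eqref{region}, $0<\beta\leq\min(1,2\alpha)$. Each of $u$ and $v^\vee-u$ is a sum of semistable classes with phases in an interval of length at most $2/3$. Hence \eqref{support} gives
$$\|u\|\lesssim\alpha m_v+\beta m_w,\qquad\|v^\vee-u\|\lesssim(1-\alpha)m_v+\beta m_w.$$
Since $u_\perp=-(v^\vee-u)_\perp$, the conditions \eqref{conds} hold, and \eqref{festimate} shows that $f(u)<0$.

For a $\sigma'$-unstable object of $\U'$, let $u$ be any proper step of its $\sigma'$-filtration. Both $u$ and $v^\vee-u$ are sums of $\sigma$-semistable classes of phases $\phi_0+O(1/\rho)$. Therefore $0<\alpha<1$, and
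$$\|u_\perp\|\lesssim\alpha(1-\alpha)m_v,\qquad|\beta|m_w\lesssim\alpha(1-\alpha)m_v/\rho.$$
By \eqref{gap}, the conditions \eqref{conds} hold and $|\beta|m_w^2\lesssim\alpha(1-\alpha)m_v^2/C$. Again $f(u)<0$.
\end{proof}

Extending from $\m_v$ to $\U'$, restricting to $\U^{ss}$, and extending to $\U$, we obtain a $\Lambda$-linear map
\begin{equation}\label{ext}
\mathsf W_v\to\RG(\U\times\EE,\Theta_w),\qquad a\mapsto\widetilde a.
\end{equation}
After tensoring with $\mathsf W_w$, it takes $\theta$ to $\theta$, because $\theta$ is compatible with all three restrictions.

\section{An exact fiber functor}

To frame semistable sheaves, one uses the sections of a high twist. This fails for two-term complexes, and we need a substitute. We begin on the plane. For $P\in\mathbf D^b(\mathbb P^2)$ and a subspace $U\subset H^0(P)$, let $U^+\subset H^0(P(1))$ be the image of $U\otimes H^0(\OO(1))$.

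\begin{lemma}\label{expand}
Assume that $P$ has cohomology sheaves in degrees $-1$ and $0$, that $\Hom(\OO_x,P)=0$ for all points $x$, and that $\mathcal H^{-1}(P)$ is torsion free with slopes $<-2$. Then $\dim U^+>\dim U$ for all $U\neq0$.
\end{lemma}

\begin{proof}
Let $U$ be a minimal counterexample, of dimension $k$. Consider the complex
$$Q=\left[\ker\left(U\otimes H^0(\OO(1))\to U^+\right)\otimes\OO(-1)\to U\otimes\OO\right]$$
in degrees $-1$ and $0$. It has a nonzero map to $P$, and $\RG(Q)=U$, $\RG(Q(1))=U^+$. We will show that $\mathcal H^0(Q)$ has finite length, and that $\mathcal H^{-1}(Q)$ is slope semistable of slope $\geq-2$. This forces $\Hom(Q,P)=0$, a contradiction.

If $U^+=0$, then $k=1$ and $Q=\Omega[1]$, so the claim holds. Otherwise, minimality shows that $\dim U^+=k$, and that the Kronecker module $(U,U^+)$ is semistable. By \cite{Ki} and \cite{SV}, some $j\times j$ matrix of linear forms then induces an isomorphism $U^j\to(U^+)^j$. We may take this matrix general. Its cokernel on $\OO(1)^j$ is a globally generated line bundle $M$ on a smooth curve $\Gamma$, and $\RG(Q\otimes M)=0$.

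On $\Gamma$, the complex $Q|_\Gamma$ is the sum of its cohomology sheaves. Its $\mathcal H^0$ is globally generated and has no sections after twisting by $M$, so it vanishes. Hence $\mathcal H^0(Q)$ has finite support. The bundle $\mathcal H^{-1}(Q)$ has rank $k$ and degree $-2k$. Its restriction to $\Gamma$ has no cohomology after twisting by $M$, so this restriction is semistable. Thus $\mathcal H^{-1}(Q)$ is semistable.
\end{proof}

\begin{lemma}\label{frame}
There is an object $G\in\mathbf D^b(X)$ such that $\RH(G,F)$ is nonzero and concentrated in degree $0$, for every nonzero subquotient $F$ of an object of class $w$ in $\mathcal S$.
\end{lemma}

\begin{proof}
These subquotients form a bounded family, by \eqref{support}. Fix a finite map $\pi:X\to\mathbb P^2$, and let $A=\pi^*\OO(1)$. Choose a line bundle $M$ with $c_1(M)=B_v+O(1)$, and put
$$P=\pi_*(F\otimes M^{-1}).$$
By Lemma \ref{slice}, $F$ has phase in $(0,1)$ for a stability condition with ample class proportional to $A$ and $B$-field $B_v+tA$, whenever $t^2A^2<\rho_v^2$. Take $t$ to be a large negative constant. Since $\pi^*$ preserves slope semistability, adjunction shows that $P$ satisfies the assumptions of Lemma \ref{expand}. So does
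$$P^\vee(-4)[1]=\pi_*\left(F^\vee[1]\otimes M\otimes K\otimes A^{-1}\right),$$
because $F^\vee[1]\in\mathcal S(-B_v,a_v)$. In particular, $\RG(P)$ and $\RG(P(1))$ have amplitude $[0,1]$.

Let $\varphi$ be a $j\times j$ matrix of linear forms. We claim that for $j$ large and $\varphi$ general, the map $H^0(P)^j\to H^0(P(1))^j$ is injective for all $F$ in the family. The argument is the dimension count of Faltings and Le Potier. Pairs consisting of an $F$ and a vector in $H^0(P)^j$ whose entries span a subspace $U$ of dimension $k\geq1$ depend on at most $jk+c$ parameters, with $c$ independent of $j$. For $\varphi$ to kill the vector is $j\dim U^+\geq j(k+1)$ linear conditions. This proves the claim. Applying it to $P^\vee(-4)[1]$, we see that $H^1(P)^j\to H^1(P(1))^j$ is surjective as well.

Let $G$ be the fiber of the transposed map $(M\otimes A^{-1})^j\to M^j$. Then $\RH(G,F)$ is the cone of $\varphi:\RG(P)^j\to\RG(P(1))^j$, so it lies in degree $0$. Its dimension is $jA\cdot\ch_1^{B_v+tA}(F)$ for some $t=O(1)$, and this is positive.
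\end{proof}

We write $\Phi(F)=\Hom(G,F)$. This functor is exact and faithful on the objects of the lemma, and it defines a vector bundle on any family of them.

Let $N'\to\m_w$ be the space of pairs $(F',y')$, where $y'\in\Phi(F')^m$ is a collection of $m$ vectors spanning $\Phi(F')$. Such pairs have no automorphisms, so $N'$ is a quasi-smooth algebraic space. It is open in a vector bundle over $\m_w$, on which the scalar automorphisms act with weight $1$. The codimension of its complement tends to infinity with $m$. Consequently, for line bundles on which the scalars act trivially,
\begin{equation}\label{pull}
\text{pullback from $\m_w$ to $N'$ is an isomorphism on $H^i$ for $i\leq m-m_0$,}
\end{equation}
where $m_0$ depends neither on $m$ nor on the line bundle. The same holds after taking the product with $\EE$ or $J\times\EE$. We fix $m$ so that this range includes $0$ and all degrees in which $\mathsf W_w$ has cohomology.

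\section{The residue formula}

\subsection{The pole of a determinant}

The section $\theta(\mathcal K)$ is undefined where $\mathcal K$ has cohomology in degree $-1$. The next lemma says that it has a simple pole there, with invertible residue.

\begin{lemma}\label{pole}
Let $T$ be a quasi-smooth algebraic space. Let $\mathcal K$ be a perfect complex on $T$ of rank $0$ and amplitude $[-1,1]$, with $h^{-1}\leq1$ at every point. Let $i:\Pi\to T$ be the derived locus of lines in $H^{-1}(\mathcal K)$, and assume that $\Pi$ is quasi-smooth. Then there is an isomorphism
$$\OO_\Pi\cong i^!(\det\mathcal K^{-1})[1],$$
under which the image of $1$ in $H^1_\Pi(T,\det\mathcal K^{-1})$ is the boundary of the section $\theta(\mathcal K)$ on $T\setminus\Pi$.
\end{lemma}

\begin{proof}
We first work on the stack $\mathfrak X$ of all such complexes, with its locus $\mathfrak D$ of lines. Smooth charts of $\mathfrak X$ are given by the spaces of complexes
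$$\OO\xrightarrow{\,a\,}\OO^{d+1}\xrightarrow{\,b\,}\OO^d.$$
The $d$ equations $ba=0$ define a complete intersection, so the charts are classical and Gorenstein. In a chart, $\mathfrak D$ is the zero locus of $a$ as a section of the complex $[\OO^{d+1}\to\OO^d]$. This is the smooth subvariety $\{a=0\}$, of codimension $1$. Hence $i^!\OO[1]$ is the invertible $\OO_{\mathfrak D}$-module
$$\mathcal Ext^1(\OO_{\mathfrak D},\OO)=\mathcal Hom(I_{\mathfrak D},\OO)/\OO.$$
By Cramer's rule, $\theta\cdot a_j$ is, up to sign, the $j$th maximal minor of $b$. So $\theta$ is a section of $\mathcal Hom(I_{\mathfrak D},\OO)$. Where $b$ is surjective, the chart is smooth and $\theta$ has a pole of order exactly $1$ along $\mathfrak D$. The remaining locus has codimension $2$ in $\mathfrak D$. Thus $\theta$ generates the invertible module everywhere, and the lemma holds on $\mathfrak X$.

The map $T\to\mathfrak X$ has base change $\Pi\to\mathfrak D$. The latter is quasi-smooth, since $\Pi$ is quasi-smooth and $\mathfrak D$ is smooth. Hence $T\to\mathfrak X$ is quasi-smooth near $\Pi$, and in particular has finite Tor dimension there. Pullback along it therefore commutes with $i^!$, and the lemma follows.
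\end{proof}

\subsection{The space of integration}

Let
$$\B=\m_w\times\mathbf P\times J\times\EE,$$
with points $(F_0,\lambda,\mu,\epsilon)$. Over $\B$, consider the families
$$F=F_0\otimes\lambda^n,\qquad V=\left(L^{\oplus n}\oplus(R\otimes\mu)\right)\otimes\lambda^s\otimes\lambda_{-r\epsilon/n}.$$
The map $(F_0,\lambda)\mapsto F$ is \'etale over the stack of semistable objects with varying determinant, since it is a base change of multiplication by $ns$ on $\mathbf P$. The twists are chosen so that, for any map $x:V\to F$ with fiber $S$, the object $S\otimes\lambda_\epsilon$ has determinant $\det E_*^{-1}$. The parameter $\mu$ will be used in Section 6.

Let $N\to\B$ be the space of pairs
$$x:V\to F,\qquad y\in\Phi(F)^m,$$
which do not factor simultaneously through a proper subobject of $F$ in $\mathcal S$. It is open in the total space of $\RH(V,F)\oplus\Phi(F)^m$, so it is quasi-smooth over $\EE$ by \eqref{amp}.

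\begin{lemma}\label{proper}
$N$ is a proper algebraic space.
\end{lemma}

\begin{proof}
This concerns only the truncations. The stack of all pairs is affine over $\B$. The scalars act on $(x,y)$ with weight $1$, so it has the same proper good moduli space as $\B$. \'Etale locally over this space, it is the quotient of an affine scheme by a reductive group \cite{AHR}, and we can apply the Hilbert-Mumford criterion to $\det\Phi$.

Degenerations of a pair correspond to decreasing filtrations $F_{\geq i}$ in $\mathcal S$ such that $(x,y)$ factors through $F_{\geq0}$. The weight is $\sum i\dim\Phi(\mathrm{gr}_iF)$. For a point of $N$ we have $F_{\geq0}=F$, so every nontrivial filtration has positive weight. For a pair outside $N$, a two-step filtration has negative weight. Thus $N$ is the semistable locus, and its quotient is projective over the good moduli space of $\B$. An automorphism $g$ of a point of $N$ is trivial, since $(x,y)$ factors through $\ker(g-1)$.
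\end{proof}

Define the derived zero locus
$$Y=\{ty=0\}\subset N\times\mathbb A^1,$$
where $t$ is the coordinate on $\mathbb A^1$. It is quasi-smooth over $\EE$, and its closed subset $Y_0=\{t=0\}$ is proper.

On $Y\setminus Y_0$ we have $y=0$. Since $\mathcal S$ is a Serre subcategory of $\mathcal A$, the map $x$ is then an epimorphism in $\mathcal A$, and $S$ is a subobject of $V$. Subobjects of $V$ satisfy $\beta\leq2\alpha$ and $\beta\leq1$, because the slopes of $V$ lie between $0$ and $2$. So we have a morphism
\begin{equation}\label{toU}
Y\setminus Y_0\to\U\times\EE,\qquad\text{given by }(S\otimes\lambda_\epsilon,\epsilon).
\end{equation}
The pullback of $\Theta_w$ is $\det\RH(S,F_*)^{-1}$, which is defined on all of $Y$. We keep the name $\Theta_w$ for it.

Since $\chi(V,F)=\chi(F,F)$, the space $Y$ has virtual dimension $q+1$ over $\EE$. In the determinant of its cotangent complex, the variables $y$ cancel against the equations $ty=0$. By (D),
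$$\omega_{Y/\EE}\cong\mathcal L\otimes\Theta_w[q+1],$$
where $\mathcal L$ is the following line bundle on $\B$:
\begin{equation}\label{L}
\mathcal L=\det\RH(F,F)\otimes\det\RH(F,F_*)^{-1}\otimes\det\RH(V,F-F_*)^{-1}.
\end{equation}
The scalar automorphisms of $F$ act trivially on $\mathcal L$.

Compactifying $\mathbb A^1$ to $\mathbb P^1$, we obtain a trace map $\mathrm{Tr}:\RG_{Y_0}(Y,\omega_{Y/\EE})\to\Lambda$. Let $\partial$ be the boundary map from the cohomology of $Y\setminus Y_0$ to cohomology with support in $Y_0$, and let $d=m\rk\Phi$. Each class $\zeta\in H^*(\B,\mathcal L)$ defines a $\Lambda$-linear functional on $\mathsf W_v$,
$$\mathrm{Res}_\zeta(a)=\mathrm{Tr}\left(\zeta\cdot\partial(t^{d-1}\,\widetilde a)\right).$$
Here $\widetilde a$ is the extension \eqref{ext}, pulled back by \eqref{toU}. We regard $\mathrm{Res}_\zeta$ as a class in $H^*(\mathsf W_v^\vee)$.

\subsection{The reproducing identity}

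For $\lambda$ in the torsion group $J[ns]$, let $\B_\lambda\subset\B$ be the corresponding fiber. We identify it with $\m_w\times J\times\EE$ by means of $(F,\mu,\epsilon)$.

\begin{proposition}\label{residue}
There are isomorphisms $\mathcal L|_{\B_\lambda}\cong\Theta_v$ such that, for all $\zeta\in H^*(\B,\mathcal L)$,
$$\mathsf D_\Lambda(\mathrm{Res}_\zeta)=\pm\sum_{\lambda\in J[ns]}\int_J\zeta|_{\B_\lambda}.$$
Here $\int_J$ is the trace $H^q(J,\OO)\to\mathbb C$.
\end{proposition}

\begin{proof}
On $Y\times N'$, let $\mathcal K$ be the total complex of
$$\OO\oplus\RH(F,F')\longrightarrow\OO\oplus\RH(V,F')\oplus\Phi(F')^m\longrightarrow\Phi(F')^m,$$
placed in positions $-1,0,1$, with maps
$$(c,g)\mapsto(tc,\ gx,\ gy-cy'),\qquad(c,\xi,z)\mapsto cy'+tz.$$
The composite is $g(ty)$, which is null-homotopic by the definition of $Y$.

The complex $\mathcal K$ has a filtration with graded pieces
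$$\left[\Phi(F')^m\xrightarrow{\,t\,}\Phi(F')^m\right],\qquad\left[\OO\xrightarrow{\,t\,}\OO\right],\qquad\RH(S,F').$$
The first is in degrees $0,1$, and the second in degrees $-1,0$. Hence $\mathcal K$ has rank $0$, and \eqref{product} gives $\det\mathcal K^{-1}\cong\Theta_w\boxtimes_\EE\Theta_v$. Moreover
\begin{equation}\label{thetaK}
\theta(\mathcal K)=\pm t^{d-1}\,\theta(\RH(S,F'))\qquad\text{for }t\neq0.
\end{equation}
By Section \ref{setting}, $\RH(F,F')$ has amplitude $[0,2]$ and $\RH(V,F')$ has amplitude $[0,1]$. So $\mathcal K$ has amplitude $[-1,1]$.

At a closed point, $H^{-1}(\mathcal K)$ consists of the pairs $(c,g)$ with
$$tc=0,\qquad gx=0,\qquad gy=cy'.$$
If $c=0$, then $(x,y)$ factors through $\ker g$, so $g=0$. Thus $h^{-1}\leq1$. If $c=1$, then $y'$ factors through the image of $g$. Hence $g$ is surjective, and it is an isomorphism because $F$ and $F'$ have the same class.

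The derived locus $\Pi$ of Lemma \ref{pole} accordingly parametrizes an isomorphism $g$, homotopies $t\simeq0$, $gx\simeq0$, $gy\simeq y'$, and one further compatibility with values in the last term $\Phi(F')^m$. Since $g$ is invertible, this compatibility determines the null-homotopy of $ty$ which is part of a point of $Y$. So $t$, $x$, $y$ and this null-homotopy are all determined by $g$. Therefore $\Pi$ is the space of isomorphisms $F\cong F'$ over $\B\times N'$, that is,
$$\Pi=J[ns]\times J\times\EE\times N'.$$
It is quasi-smooth and contained in $Y_0\times N'$.

Now apply Lemma \ref{pole} and tensor with $\mathcal L$. We obtain
$$\mathcal L|_\Pi\cong i^!\left(\omega_{Y/\EE}\boxtimes_\EE\Theta_v\right)[-q]\cong\omega_{\Pi/\EE\times N'}\otimes\Theta_v[-q]\cong\Theta_v.$$
By \eqref{pull}, this isomorphism descends to the $\B_\lambda$.

We compute the trace of $\zeta\cdot\partial\theta(\mathcal K)$ along $Y\times N'\to\EE\times N'$ in two ways. By \eqref{thetaK}, and since \eqref{ext} takes $\theta$ to $\theta$, it is the pullback of $\pm\mathsf D_\Lambda(\mathrm{Res}_\zeta)$ to $\EE\times N'$. On the other hand, $\theta(\mathcal K)$ extends to the complement of $\Pi$. By Lemma \ref{pole}, the class $\zeta\cdot\partial\theta(\mathcal K)$ is then the pushforward of $\zeta|_\Pi$. Its trace is the trace of $\zeta|_\Pi$ along $\Pi\to\EE\times N'$, which is the pullback of the right hand side. We conclude by \eqref{pull}.
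\end{proof}

\section{Strange duality}

\subsection{Varying the determinant}

If $q=p_g=0$, then $\B=\m_w$, and Proposition \ref{residue} already exhibits a right inverse of $\mathsf D$. In general, we must extend classes from the fiber $\B_1$ to $\B$. The parameter $\mu$ makes this possible in the directions of $J$. The parameter $\epsilon$ makes it possible in the derived directions, and this is the reason for working over $\Lambda$.

\begin{proposition}\label{onto}
The map $\mathsf D_\Lambda$ is surjective on cohomology.
\end{proposition}

\begin{proof}
Write $\lambda=\lambda^\circ\otimes\lambda_\delta$ with $\lambda^\circ\in J$ and $\delta\in\EE$. Let $\mathcal L^\circ$ be the restriction of $\mathcal L$ to $\mu=1$.

Only the last factor of \eqref{L} depends on $\mu$. Decompose
$$F-F_*=(F-F_*\otimes\lambda^n)+F_*\otimes(\lambda^n-1).$$
Since $R$ has rank $0$, twisting it by $\mu$ does not change its determinant. By Lemma \ref{split}, the first summand contributes no dependence on $\mu$. The contribution of the second is computed on the curves $C_i$, where it is a Deligne pairing. The maps $\EE\to\mathrm{Pic}(C_i)$ are constant, so we find
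$$\mathcal L\cong\mathcal L^\circ\otimes\mathcal N,\qquad\mathcal N=\bigotimes_i\langle\lambda^\circ,\mu\rangle_{C_i}^{\pm ns},$$
with the same sign for all $i$. The $C_i$ are ample, so the maps $J\to\mathrm{Pic}^0(C_i)$ have finite kernel. Hence $\mathcal N$ is the pullback of the Poincar\'e bundle under an isogeny $J\to\widehat J$ in the variable $\lambda^\circ$. The kernel $J'$ of this isogeny contains $J[ns]$.

The pushforward of $\mathcal N$ along the variable $\mu$ is $\OO_{J'}[-q]$, by \cite{Mu}. Therefore
$$\RG(\B,\mathcal L)=\bigoplus_{\lambda^\circ\in J'}\RG\left(\m_w\times\{\lambda^\circ\}\times\EE\times\EE,\,\mathcal L^\circ\right)[-q].$$
Let $\zeta$ correspond to a class $\zeta^\circ$ in the summand $\lambda^\circ=1$. It restricts to zero on $\B_\lambda$ for $\lambda\neq1$. On $\B_1$, it restricts to the product of a generator of $H^q(J,\OO)$ with $\zeta^\circ|_{\delta=0}$. On such classes, which have top degree along $J$, the isomorphism $\mathcal L|_{\B_1}\cong\Theta_v$ acts through its restriction to $\mu=1$. By Proposition \ref{residue}, it remains to show that restriction to $\delta=0$ is surjective on the cohomology of $\mathcal L^\circ$ over $\m_w\times\EE\times\EE$.

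On this stack, Serre duality rewrites \eqref{L} as
$$\mathcal L^\circ\cong\det\RH(F_0,F_0)\otimes\det\RG\left((F_0-F_*)\otimes\Psi\right),$$
where we have dropped a trivial line bundle from $\EE\times\EE$, and where
$$\Psi=F_*^\vee\otimes K\otimes\lambda_{n\delta}-V_0^\vee\otimes\lambda_{r\delta+r\epsilon/n}.$$
The determinant of $\Psi$ is a constant line bundle twisted by $\lambda_{n(s-r)\delta-r\epsilon}$. It is invariant under the retraction
$$(\delta,\epsilon)\mapsto\left(0,\ \epsilon+\frac{n(r-s)}r\,\delta\right).$$
By Lemma \ref{split}, $\mathcal L^\circ$ is isomorphic to the pullback of $\mathcal L^\circ|_{\delta=0}$ under this retraction. So restriction to $\delta=0$ is surjective.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
The exterior algebra $\Lambda$ is self-dual up to a shift. So the $\Lambda$-linear dual of a perfect module is its $\mathbb C$-linear dual, up to a shift. Proposition \ref{onto} therefore gives
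$$\dim H^*(\mathsf W_v)=\dim H^*(\mathsf W_v^\vee)\geq\dim H^*(\mathsf W_w).$$
The assumptions are symmetric in $v$ and $w$, so the opposite inequality holds too. Hence $\mathsf D_\Lambda$ is a quasi-isomorphism. Taking the derived fiber at $\epsilon=0$ shows that $\mathsf D$ is an isomorphism in every degree.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
The equality of Euler characteristics is immediate. A quasi-smooth stack of the expected dimension coincides with its truncation, so line bundles on it have no cohomology in negative degrees. If this is the case for both stacks, the theorem excludes cohomology in positive degrees.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
For a general rational perturbation, all semistable objects of class $v$ are stable, and their moduli space is smooth and projective \cite{MYY}, \cite{BM1}. The trace-free obstructions vanish, so the derived stack with fixed determinant is a $\mathbb G_m$-gerbe over $M_v$.

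If the perturbation is small, $\m_v$ is a union of Harder-Narasimhan strata for the perturbed condition, and all factors lie in $\mathcal S(B_w,a_w)$. Their duals have $\sigma$-phases $\phi_0+O(1/\rho)$. The last paragraph of the proof of Proposition \ref{extend} applies to these strata, and gives $\RG(\m_v,\Theta_w)=\RG(M_v,\Theta_w)$. The same holds for $w$. These restrictions preserve $\theta$, so the statement follows from Theorem \ref{main}.
\end{proof}

\end{document}
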